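# Finite sections of the double-layer operator are stable on every polyhedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergence proofs for Galerkin and collocation methods for the double-layer equation on a polyhedron have required an extra hypothesis at the vertices. We show that Elschner's finite-section hypothesis always holds: on any polyhedral cone, the restrictions of the boundary integral operator to arbitrary measurable subsets are uniformly invertible. The proof rests on a Kato-type inequality for double-layer potentials. We deduce that Galerkin, collocation and Nyström methods, with a local modification, converge on every polyhedron. We also show that the modification cannot be dropped. On a certain star-shaped pyramid, the unmodified piecewise constant Galerkin and centroid collocation methods diverge on conforming, shape-regular, quasi-uniform meshes.

## 1. Introduction

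A *polyhedron* is a bounded domain $\Omega\subset\mathbb R^3$ whose boundary $\Gamma$ is a connected closed 2-manifold triangulated by finitely many plane triangles, its *faces*. Adjacent faces may be coplanar. Every Lipschitz polyhedron with connected boundary qualifies. A *cone* is the surface formed by the rays from $0$ through a simple closed geodesic polygon on the unit sphere. We take its faces to be sectors of opening less than $\pi$.

On either kind of surface, with $n$ the outward normal, put
$$k(x,y)=\frac{n(y)\cdot(y-x)}{2\pi|x-y|^3},\qquad K\varphi(x)=\int k(x,y)\varphi(y)\,dy .$$
On $\Gamma$ we have $K1=1$, and the interior Dirichlet problem leads to
$$(I+K)\varphi=g.\tag{1}$$
In the notation of [4], $I+K=2(\frac12I-D)$. The kernel is real, so we work with real functions.

### Previous results

Equation (1) is well posed in $L^2(\Gamma)$ for Lipschitz $\Gamma$ (Verchota [16]; see also [7]), and in $C(\Gamma)$ (Rathsfeld [15], Grachev and Maz'ya [11]). Much less is known about its discretization. The history is surveyed in [17] and [4, §1].

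* **Collocation.** The classical theory requires $K$ to have essential norm below 1 in a weighted supremum norm. Suitable weights exist for convex polyhedra, rectangular ones [1, 14], and Hansen's class [12]. Wendland [17] lists the general case as open.
* **Galerkin methods.** Elschner [8, 9] proved convergence of $h$ and $hp$ methods under a *finite-section hypothesis*. As stated in [4, §1], it requires $I+K$ to be injective on $L^2(\Sigma)$ or on $L^\infty(\Sigma)$, where $\Sigma$ is the tangent cone at a vertex with strips along its edges deleted. It was known to follow from essential norm bounds.
* **Obstructions.** Chandler-Wilde and Spence [4] found Lipschitz polyhedra for which no such weight exists and $I+K$ is not coercive plus compact. This closed both proposed routes to Elschner's hypothesis. They also obtained divergent Galerkin methods. Their trial spaces are constructed abstractly, between two boundary element spaces, rather than as the piecewise polynomials on a mesh. In [5] they restored convergence by changing the integral equation.

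On general Lipschitz boundaries even the $L^2$ essential spectral radius of $K$ can exceed 1 (Colbrook and Sadeghi [6]).

### New results

**Theorem 1.** *Let $S$ be a cone and $2\le p\le\infty$. There is $C$ such that, for every measurable $a:S\to[-1,1]$, the operator $I+aK$ is invertible on $L^p(S)$ and $\|(I+aK)^{-1}\|\le C$.*

Take $a=\pm1_\Sigma$. A solution of $\varphi+aK\varphi=f$ is supported in $\Sigma$ whenever $f$ is. Hence $I\pm K$ is uniformly invertible on $L^p(\Sigma)$ for **every** measurable $\Sigma\subset S$. In particular, **Elschner's hypothesis holds, in both forms, for every Lipschitz polyhedron.**

**Theorem 2.** *The same conclusion holds on the boundary $\Gamma$ of any polyhedron, for all measurable $a:\Gamma\to[0,1]$.*

Let $\mathcal V$ be the set of vertices and $E$ the union of the closed edges. Put $r(x)=\operatorname{dist}(x,\mathcal V)$ and $d(x)=\operatorname{dist}(x,E)$. A *cell* is a convex polygon contained in a face. A finite family $\mathcal T$ of nonoverlapping cells is *$\eta$-fine* if
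$$\operatorname{diam}T\le\eta\operatorname{dist}(T,\mathcal V)\qquad(T\in\mathcal T).$$
No shape regularity is required, so anisotropic refinement at the edges is allowed. A shape-regular quasi-uniform mesh becomes $\eta$-fine once a bounded number of elements around each vertex is set aside.

**Theorem 3.** *For every polyhedron there are $\eta,h_0,C>0$ with the following properties. Here $\varphi$ solves (1).*

**(a) Galerkin.** *Let $\mathcal T$ be $\eta$-fine and $V=\bigoplus_{T\in\mathcal T}V_T$, where each $V_T\subset L^2(T)$ is finite-dimensional and contains the constants. For $g\in L^2(\Gamma)$, the Galerkin equations have a unique solution $\varphi_h\in V$, and*
$$\|\varphi-\varphi_h\|_2\le C\inf_{\psi\in V}\|\varphi-\psi\|_2 .$$

**(b) Collocation.** *Partition $\Gamma$ into an $\eta$-fine family and one neighbourhood $T_v$ of each vertex $v$, all of diameter at most $h_0$. Let $\Pi$ be piecewise constant interpolation, at any interior point of each cell and at $v$ on $T_v$. For $g\in C(\Gamma)$ we have $\varphi\in C(\Gamma)$, the equation $\Pi(I+K)\varphi_h=\Pi g$ has a unique solution in the range of $\Pi$, and*
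$$\|\varphi-\varphi_h\|_\infty\le C\|\varphi-\Pi\varphi\|_\infty .$$
*Polynomial interpolation with Lebesgue constant at most $L_0$ may be used on the cells with $\operatorname{diam}T\le\eta\operatorname{dist}(T,E)$. The constants then depend also on $L_0$.*

**(c) Nyström.** *Take finitely many nodes $x_i\in\Gamma\setminus E$ and weights $\lambda_i$. Suppose there are disjoint measurable sets $T_i$, each in the face of $x_i$ and within distance $\eta d(x_i)$ of $x_i$, with $|\lambda_i/|T_i|-1|\le\eta$. Set $k(x_i,x_i)=0$. Then the matrix $(\delta_{ij}+\lambda_jk(x_i,x_j))$ has condition number at most $C$, in $\ell^\infty$ and in $\lambda$-weighted $\ell^2$.*

*Suppose also that $\max_i\operatorname{diam}(T_i\cup\{x_i\})$, $\max_i|\lambda_i/|T_i|-1|$ and $|\Gamma\setminus\bigcup T_i|$ tend to zero. Then, for $g\in C(\Gamma)$, the discrete solutions, viewed as step functions, converge to $\varphi$ in $L^2$.*

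**Theorem 4.** *There is a star-shaped Lipschitz pyramid with the following property. For each of the piecewise constant Galerkin and centroid collocation methods, there are conforming, shape-regular, quasi-uniform triangulations, with mesh width tending to zero, on which the unmodified method does not converge. Either infinitely many of the matrices are singular, or the discrete solutions are unbounded for some $g$. For Galerkin, $g\in L^2(\Gamma)$ and the norm is that of $L^2$. For collocation, $g\in C(\Gamma)$ and the norm is that of $L^\infty$.*

### The idea

We follow the strategy that Fermo and Laurita [10] use for a plane corner. They split off a wedge operator of norm below one and make the discretization preserve that bound. To achieve this they modify the scheme in a shrinking neighbourhood of the corner, keeping the exact wedge operator at the corner itself. They credit the modification to Mastroianni and Monegato; related cut-offs appear in [3].

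In three dimensions this handles the edges. At a vertex, however, the remainder is neither small nor compact, and the modification itself might destroy invertibility. Our new ingredient shows that it cannot. A null vector of $I+aK$ satisfies $|\varphi|\le|K\varphi|$, and this makes the even part of the modulus of its potential subharmonic across each face.

This is a relative of Kato's inequality [13]. For smooth surfaces, a dual transmission problem with a variable coefficient in $[-1,1]$ occurs in Portenko's theory of diffusions with membranes; see [2].

## 2. The wedge part and the remainder

Let $S$ be $\Gamma$ or a cone. The kernel vanishes when $x$ and $y$ lie on the same face. For every face $F$ and every $x\in\mathbb R^3$,
$$|k|\le C|x-y|^{-2},\qquad|\nabla_xk|\le C|x-y|^{-3},\qquad\int_F|k(x,y)|\,dy\le1.\tag{2}$$

Let $x,y$ lie on different faces. If these share an edge $e$, then $|x-y|\ge c\operatorname{dist}(x,e)$. Otherwise $|x-y|\ge c\,r(x)$. In both cases $|x-y|\ge c\,d(x)$. It follows that, along the open faces,
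$$|\nabla K\varphi|\le C\|\varphi\|_\infty/d.\tag{3}$$

Fix a smooth $\zeta:\mathbb R\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. For a small $\kappa>0$ write $K=W+R$, where
$$W(x,y)=k(x,y)\,\zeta\!\left(\frac{2|x-y|}{\kappa r(x)}\right).$$
Let $|W|$ be the operator with kernel $|W(x,y)|$. Call a positive function $m$ on $\mathbb R^3\setminus\mathcal V$ *slow* if $|\nabla\log m|\le7/r$.

On a cone put $\mu(x,y)=r(x)/(r(x)+|x-y|)^3$. On $\Gamma$, add 1 to this expression. For $\varphi\ne0$ the function
$$m_\varphi(x)=\int_S\mu(x,y)|\varphi(y)|\,dy$$
is slow. On $S$ it is bounded by a multiple of the Hardy–Littlewood maximal function, so $\|m_\varphi\|_p\le C\|\varphi\|_p$ for $p>1$.

**Lemma 5.** *For small $\kappa$ there is $q<1$ such that:*

1. *$|W|$ has norm at most $q$ on $L^p(S)$, for $2\le p\le\infty$;*
2. *$|W|(md^{-\beta})\le q\,md^{-\beta}$ for all slow $m$ and $0\le\beta\le\frac12$;*
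3. *$|R(x,y)|+r(x)|\nabla_xR(x,y)|\le C\mu(x,y)$.*

*Proof.* If $W(x,y)\ne0$, then $x$ and $y$ lie on the two faces at some edge $e$, and both lie in $N_e=\{\operatorname{dist}(\cdot,e)<C\kappa r\}$. For small $\kappa$ the sets $N_e$ are disjoint, and on $N_e$ the function $d$ is the distance to the line of $e$.

Extend the two faces to half-planes, meeting at the angle $\theta\in(0,2\pi)$. Let $s,t$ be the distances of $x,y$ from their common line. Integrating $|k|$ parallel to that line gives
$$k_\theta(s,t)=\frac{s|\sin\theta|}{\pi(s^2+t^2-2st\cos\theta)}.$$
The classical Mellin integral is
$$\int_0^\infty k_\theta(s,t)\,t^{-\beta}dt=\frac{\sin(\beta|\pi-\theta|)}{\sin\beta\pi}\,s^{-\beta}.$$
For $\beta=0$ the factor is $|\pi-\theta|/\pi$. These factors are at most some $q_0<1$, for all edges and all $0\le\beta\le\frac12$.

The case $\beta=0$ bounds the $L^\infty$ norm by $q_0$. Also $\int_0^\infty k_\theta(s,t)s^{-1/2}ds=|\cos(\theta/2)|\,t^{-1/2}$, so Schur's test with $d^{-1/2}$ bounds the $L^2$ norm by $q_0$. Interpolation gives the same bound for the other $p$. A slow function satisfies $m(y)\le(1-\kappa)^{-7}m(x)$ when $|x-y|\le\kappa r(x)$. So parts 1 and 2 hold with $q=q_0(1-\kappa)^{-7}$, which is less than 1 for small $\kappa$.

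On the support of $R$ we have $|x-y|\ge c(r(x)+|x-y|)$. If the face of $y$ contains a vertex nearest to $x$, then $|n(y)\cdot(y-x)|\le r(x)$. Otherwise $S=\Gamma$ and $r(x)+|x-y|\ge c$. In both cases part 3 follows from (2). ∎

We use the *method of continuity* several times: if $I+\sigma A$ is bounded below uniformly for $\sigma\in[0,1]$, then $I+A$ is invertible.

## 3. A Kato inequality and uniqueness

In this section $S$ is $\Gamma$, a cone, or a cylinder $Z=\gamma\times\mathbb R$ over a simple closed plane polygon $\gamma$. The cylinder is needed only for Theorem 4. In each case $\mathbb R^3\setminus S$ has two components. Put $O=\mathbb R^3\setminus\{0\}$ for a cone and $O=\mathbb R^3$ otherwise.

Call $\varphi$ *tame* if it is bounded or, in the case of a cone, if $|\varphi|\le C(1+|x|^{-1})$. Its potential
$$u(x)=\int_Sk(x,y)\varphi(y)\,dy$$
is harmonic off $S$. By (2), it is bounded on compact subsets of $O$. On a cone one also uses $|k|\le C|x|\,|x-y|^{-3}$, which holds because $n(y)\cdot y=0$.

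The contribution of one face to $u$ is a Poisson integral, extended oddly across the plane of that face. Hence the interior and exterior normal limits of $u$ are, almost everywhere, $K\varphi+\varphi$ and $K\varphi-\varphi$.

The mean of $|x-y|^{-1}$ over $|x|=\rho$ is $1/\max(\rho,|y|)$. Differentiating in $y$ and applying Fubini's theorem gives
$$\operatorname*{mean}_{|x|=\rho}u=\int_{S\cap\{|y|>\rho\}}\frac{n(y)\cdot y}{2\pi|y|^3}\,\varphi(y)\,dy.\tag{4}$$
This is zero on a cone, zero for large $\rho$ on $\Gamma$, and $O(\rho^{-2})$ on $Z$.

Call $\psi\in C_c^\infty(O)$ *even* if, near each point of each open face, it is invariant under reflection in that face. For even $\psi$ define
$$\Lambda(\psi)=\int_{\mathbb R^3}|u|\,\Delta\psi .$$

**Lemma 6.** *Let $\varphi$ be tame, with $|\varphi|\le|K\varphi|$ almost everywhere. Then $\Lambda(\psi)\ge0$ for all even $\psi\ge0$. If $\Lambda=0$, then $u\ge0$ everywhere or $u\le0$ everywhere.*

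*Proof.* Let $B$ be a ball centred on an open face and meeting no other face. Split $u=u_e+u_o$ into its even and odd parts under reflection in this face.

The other faces contribute to $u$ a function that is harmonic in $B$ and equals $K\varphi$ on $B\cap S$. Thus $u_e$ is harmonic in all of $B$ and equals $K\varphi$ on $B\cap S$. The function $|u_o|$ is at most the Poisson integral of $|\varphi|$ over the face, plus a continuous function vanishing on $B\cap S$. Since $|\varphi|\le|u_e|$ almost everywhere on $B\cap S$,
$$\limsup_{x\to x_0}|u_o(x)|\le|u_e(x_0)|\qquad(x_0\in B\cap S).$$

The even part of $|u|$ is
$$U=\tfrac12\bigl(|u_e+u_o|+|u_e-u_o|\bigr)=\max(|u_e|,|u_o|).$$
It therefore extends continuously to $B$, with $U=|u_e|$ on $B\cap S$. It is subharmonic off $S$. At $x_0\in B\cap S$, the means over small spheres about $x_0$ satisfy
$$U(x_0)=|u_e(x_0)|\le\operatorname{mean}|u_e|\le\operatorname{mean}U.$$
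So $U$ is subharmonic in $B$. Consequently $\Lambda(\psi)=\int U\Delta\psi\ge0$ for reflection-symmetric $\psi\ge0$ supported in $B$. Since $|u|$ is subharmonic off $S$, a partition of unity made of even functions gives $\Lambda(\psi)\ge0$ for every even $\psi\ge0$ vanishing near $E$.

We now remove that restriction. Near a vertex $v$ of $\Gamma$, multiply $\psi$ by $1-\zeta(|x-v|/\delta)$. This preserves evenness and changes $\Delta\psi$ by $O(\delta)$ in $L^1$. Once $\psi$ vanishes near the vertices, multiply it by $\zeta(\log d(x)/\log\delta)$, with a new small $\delta$. This also preserves evenness. Because $\log d$ is harmonic in a punctured neighbourhood of an open edge, it changes $\Delta\psi$ by $O(1/|\log\delta|)$ in $L^1$. As $u$ is locally bounded in $O$, the inequality passes to the limit.

Suppose $\Lambda=0$. Then $U$ is harmonic in $B$. Choose the sign so that $\pm u_e\ge0$ at the centre. The nonnegative harmonic function $U\mp u_e$ vanishes at the centre, hence throughout $B$. Thus $|u_o|\le\pm u_e$, and $\pm u\ge0$ in $B$.

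Off $S$ the function $|u|$ is harmonic, so in each component $u$ is identically zero or nowhere zero. The ball $B$ meets both components, so $u$ cannot have opposite signs in them. ∎

By positivity,
$$|\Lambda(\psi)|\le\|\psi\|_\infty\,\Lambda(\Psi)\quad\text{if }\Psi\ge0\text{ is even and }\Psi=1\text{ on }\operatorname{supp}\psi.\tag{5}$$

**Weak limits.** Suppose $|\varphi_j|\le Cw_0$, where $w_0=|x|^{1/2}+|x|^{-3/2}$ on a cone and $w_0=1$ otherwise. Along a subsequence, $\varphi_j/w_0$ converges weak-\* to some $\varphi/w_0$. For $x\notin E$ the function $k(x,\cdot)w_0$ is integrable. So the potentials converge pointwise off $S$, and boundedly on compact subsets of $O$. Likewise $K\varphi_j\to K\varphi$ locally uniformly on the open faces.

The values $\Lambda(\psi)$ therefore converge. The inequality $|\varphi_j|\le|K\varphi_j|+o(1)w_0$ gives $|\varphi|\le|K\varphi|$. The equation $\varphi_j+a_jK\varphi_j=0$ gives $\varphi+aK\varphi=0$, where $a$ is a weak-\* limit of the $a_j$.

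**Proposition 7.** *On a cone, a tame $\varphi$ with $|\varphi|\le|K\varphi|$ is zero.*

*Proof.* Let $M(\rho)$ be the mean of $|u|$ over $|x|=\rho$, and put $F=\rho M$. Radial test functions are even, and for them
$$\Lambda(\psi)=4\pi\int_0^\infty F(\rho)\,(\rho\psi)''\,d\rho.$$
So $F$ is convex. If $F$ is affine, then $\Lambda=0$ by (5). In that case $u$ has one sign by Lemma 6, and $u=0$ by (4).

In general $0\le F\le C(1+\rho)$. By convexity, the finite limits $\alpha=\lim_{\rho\to\infty}F/\rho$ and $\alpha'=F(0+)$ exist. Take a weak limit of $\varphi(\lambda x)$ as $\lambda\to\infty$, and a weak limit of $\lambda\varphi(\lambda x)$ as $\lambda\to0$. Both limits satisfy the hypotheses of the proposition, and their functions $F$ are $\alpha\rho$ and $\alpha'$. The affine case gives $\alpha=\alpha'=0$.

Since $F$ is convex and $F(0+)=0$, the nonnegative function $F/\rho$ is nondecreasing. Its limit is zero, so $u=0$. The jump relations give $\varphi=0$. ∎

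**Proposition 8.** *On $\Gamma$ or $Z$, a bounded solution of $\varphi+aK\varphi=0$ with $0\le a\le1$ is zero.*

*Proof.* **The case $\Lambda=0$.** We may assume $u\ge0$. We claim that $u$ vanishes in the exterior component. On $\Gamma$ this follows from (4).

On $Z$, write $x=(\xi,t)\in\mathbb R^2\times\mathbb R$ and suppose $u>0$ in the exterior. The function $f=|\xi|^{1/2}-\frac13|x|^{1/2}$ satisfies $\Delta f=\frac14(|\xi|^{-3/2}-|x|^{-3/2})\ge0$ off the axis. Its Kelvin transform $|x|^{-2}f$ is subharmonic there and homogeneous of degree $-\frac32$. It is positive exactly where $|\xi|>|x|/9$. The maximum principle, applied in this region outside a large ball, gives $u\ge c|x|^{-2}f$. The spherical means of $u$ are then at least $c\rho^{-3/2}$, contradicting (4).

So the exterior limit $K\varphi-\varphi$ vanishes. Hence $(1+a)\varphi=0$, and $\varphi=0$.

**Proof that $\Lambda=0$.** On $\Gamma$ take $\Psi_L=\zeta(|x|/L)$. Since $u=O(|x|^{-2})$, we have $\Lambda(\Psi_L)=O(1/L)$, and (5) applies.

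On $Z$ take $\Psi_L=\zeta(|t|/L)\zeta(|\xi|/L)$, which is even for large $L$. Integrating the bound $|k|\le C|x-y|^{-2}$ over its support gives
$$\Lambda(\Psi_L)\le C\int_Z\frac{L}{(L+|t|)^2}\,|\varphi(\xi,t)|\,d\xi\,dt\le C'.\tag{6}$$
Fix an even $\psi\ge0$. By (5) and (6), the values of $\Lambda$ on any family of disjoint axial translates of $\psi$ have a finite sum. Thus $\Lambda$ tends to zero on translates of $\psi$ going to infinity.

Every weak limit of translates of $\varphi$ going to infinity therefore solves an equation of the same type, with $\Lambda=0$. By the first case, every such limit is zero. Hence the translates of $K\varphi$ tend to zero pointwise and boundedly. Since $|\varphi|\le|K\varphi|$,
$$\int_{\gamma\times[t,t+1]}|\varphi|\to0\qquad(|t|\to\infty).$$
The integral in (6) now tends to zero as $L\to\infty$. By (5), $\Lambda=0$. ∎

## 4. Uniform invertibility

On a cone, a *$\delta$-weight* is a positive, locally Lipschitz function $w$ of $\rho=|x|$ with $-1-\delta\le\rho w'/w\le\delta$. For $\delta\le\frac12$ it is slow, and Lemma 5 shows that $K$ is bounded on $wL^\infty$.

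**Lemma 9.** *There are $\delta\in(0,\frac12]$ and $C$ such that*
$$\|\varphi/w\|_\infty\le C\|(\varphi+aK\varphi)/w\|_\infty$$
*for all $\delta$-weights $w$, all $|a|\le1$ and all $\varphi\in wL^\infty$.*

*Proof.* Otherwise there are $(1/j)$-weights $w_j$ and functions $\varphi_j$ with $\|\varphi_j/w_j\|_\infty=1$ and
$$|\varphi_j|\le|K\varphi_j|+w_j/j\le(q+1/j)w_j+|R\varphi_j|.$$
For large $j$ there are points $x_j$ with $|R\varphi_j(x_j)|\ge\frac12(1-q)w_j(x_j)$. After dilating and normalizing, we may assume that $|x_j|=1$, that $w_j(1)=1$, and that $x_j$ converges.

Then $|\varphi_j|\le\max(\rho^{1/j},\rho^{-1-1/j})\le w_0$. A weak limit $\varphi$ is tame and satisfies $|\varphi|\le|K\varphi|$. By Proposition 7, $\varphi=0$. By Lemma 5(3), the functions $R(x_j,\cdot)w_0$ converge in $L^1$. So $R\varphi_j(x_j)\to0$, a contradiction. ∎

### Proof of Theorem 1

By the method of continuity, it suffices to prove $\|\varphi\|_p\le C\|f\|_p$ for $f=(I+aK)\varphi$. For $p=\infty$ this is Lemma 9 with $w=1$.

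Let $2\le p<\infty$. Put $G=(I+aW)^{-1}$ and $\varphi_1=\varphi-Gf$. Then
$$\varphi_1=-GaR\varphi,\qquad(I+aK)\varphi_1=-aRGf.$$
Hölder's inequality gives $|R\varphi|\le C\rho^{-2/p}\|\varphi\|_p$. By Lemma 5(2) and the Neumann series for $G$, the function $\varphi_1$ obeys a bound of the same form. Hence $\varphi_1\in w_iL^\infty$ for each of the $\delta$-weights
$$w_i=\max\bigl((2^{-i}\rho)^{\delta},(2^{-i}\rho)^{-1-\delta}\bigr),\qquad i\in\mathbb Z.$$

Let $A_i=S\cap\{2^i\le\rho<2^{i+1}\}$ and $m=m_{Gf}$. Since $0\le2/p\le1$, Lemma 9 with the weight $w_i$ gives
$$2^{2i/p}\|\varphi_1\|_{L^\infty(A_i)}\le C\sum_j2^{-\delta|i-j|}\,2^{2j/p}\sup_{A_j}m .$$
Because $m$ is slow, $2^{2j/p}\sup_{A_j}m\le C\|m\|_{L^p(A_j)}$. Young's inequality for sequences yields $\|\varphi_1\|_p\le C\|m\|_p\le C\|f\|_p$. Finally, $\|Gf\|_p\le\|f\|_p/(1-q)$. ∎

The method of continuity also applies on $L^{p_1}\cap L^{p_2}$. So the inverses for different exponents agree on intersections.

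### Proof of Theorem 2

Choose a finite smooth partition of unity $\{\omega\}$ on $\Gamma$ such that, near each $\operatorname{supp}\omega$, the surface coincides with a translated cone $S$. Let $a_\omega$ equal $a$ on $\operatorname{supp}\omega$ and zero elsewhere on $S$. With $K_S$ the operator on $S$,
$$(I+a_\omega K_S)(\omega\varphi)=\omega(I+aK)\varphi+a_\omega[K,\omega]\varphi.\tag{7}$$

The commutator has kernel $O(|x-y|^{-1})$, so it maps $L^2$ to $L^4$ and $L^4$ to $L^\infty$. Smoothly removing the part $|x-y|<\epsilon$ changes it by $O(\epsilon)$ in norm and leaves a bounded kernel that is Lipschitz in $x$. Hence it sends bounded weakly null sequences in $L^p$ to norm null sequences. For $p=\infty$, "weakly" means weak-\*.

Suppose that $\|\varphi_j\|_p=1$ and $(I+a_jK)\varphi_j\to0$. Pass to weak limits $\varphi$ and $a$. Since $K\varphi_j\to K\varphi$ locally uniformly on the open faces, $\varphi+aK\varphi=0$. Two applications of (7) and Theorem 1 give $\varphi\in L^4$ and then $\varphi\in L^\infty$. By Proposition 8, $\varphi=0$.

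Now (7) and Theorem 1 give $\|\omega\varphi_j\|_p\to0$ for every $\omega$, a contradiction. The method of continuity completes the proof. ∎

## 5. Proof of Theorem 3

Let $\mathcal T$ be $\eta$-fine, and let $\chi$ be the indicator of the union of its cells. Consider two cases:

* $p=2$, and $P$ is the orthogonal projection onto the space $V$ of part (a);
* $p=\infty$, and $P$ is piecewise constant interpolation on the cells, extended by zero.

In the second case $P$ is applied only to bounded functions that are continuous on the open faces. In both cases $\|PW\|\le q$.

**Proposition 10.** *For small $\eta$, we have $\|\varphi\|_p\le C\|(I+PK)\varphi\|_p$ for all $\varphi\in L^p(\Gamma)$, with $C$ depending only on $\Gamma$.*

*Proof.* Put $f=(I+PK)\varphi$ and
$$\psi=(I+\chi W)^{-1}\chi R\varphi,\qquad H=R\varphi-W\psi,$$
$$f_1=(I+PW)^{-1}f,\qquad e=(I+PW)^{-1}(P-\chi)H.$$
Then $\psi=\chi H$ and $(I+PW)(\varphi+\psi)=f-(P-\chi)H$. Consequently
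$$\varphi+\psi=f_1-e,\qquad(I+\chi K)\psi=\chi R(f_1-e).$$
By Theorem 2, $\|\psi\|_p\le C(\|f\|_p+\|Re\|_p)$. The same bound follows for $R\varphi=R(f_1-e-\psi)$, and then for $\varphi=f_1-(I+PW)^{-1}PR\varphi$. It therefore suffices to prove, for some $\beta>0$, that
$$\|Re\|_p\le C\eta^\beta\|\varphi\|_p.\tag{8}$$

Fix $\beta\in(0,\frac14]$ with $3^\beta q<1$. Put $m=m_\varphi$ and $b=\min(1,\eta r/d)^\beta$. Lemma 5 gives $|\psi|+|H|\le Cm$. The kernel of $W$ has $x$-gradient $O(|x-y|^{-3})$ and is supported where $c\,d(x)\le|x-y|\le\kappa r(x)$. Hence $|\nabla H|\le Cm/d$ along the faces.

For $x\in T$, use the gradient bound if $d(x)\ge2\eta r(x)$, and the bound on $|H|$ otherwise. This gives
$$\operatorname{osc}_TH\le C\,m(x)\,b(x)\qquad(x\in T).\tag{9}$$

The mean of $(r/d)^{1/2}$ over each set $\Gamma\cap B(y,r(y)/2)$ is bounded. On these sets $m$ and $\mu(x,\cdot)$ are comparable to constants. Covering $\Gamma\setminus\mathcal V$ by such sets with bounded overlap, we obtain
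$$\|mb\|_2\le C\eta^\beta\|m\|_2,\qquad\int_\Gamma\mu(x,y)b(y)\,dy\le C\eta^\beta.\tag{10}$$

Let $p=2$. Each $V_T$ contains the constants, so (9) and (10) give $\|(P-\chi)H\|_2\le C\eta^\beta\|\varphi\|_2$. This implies (8).

Let $p=\infty$. By (9), $|(P-\chi)H|\le C\|\varphi\|_\infty b$. Lemma 5(2), applied to $1$ and to $r^\beta d^{-\beta}$, gives $|W|b\le qb$. On a cell, $b$ varies by a factor of at most $3^\beta$. So $PW$ has norm at most $3^\beta q<1$ on $bL^\infty$, and $|e|\le C\|\varphi\|_\infty b$. Now (10) gives (8). ∎

**Part (a).** The Galerkin equations are $(I+PK)\varphi_h=Pg$ in $V$. By Proposition 10 they are uniquely solvable. The error bound follows from $(I+PK)(\varphi-\varphi_h)=\varphi-P\varphi$.

**Part (b).** Let $\psi$ be bounded and continuous at a point $x\in\Gamma$. By (2) and $K1=1$, the function $K\psi$ extends continuously to $x$, with
$$K\psi(x)=\psi(x)+\int_\Gamma k(x,y)\bigl(\psi(y)-\psi(x)\bigr)dy.\tag{11}$$
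This defines the collocation equation at a vertex. It also shows that $K$ preserves $C(\Gamma)$. By Theorem 2 and the method of continuity, $I+K$ is invertible on $C(\Gamma)$.

Let $P=\chi\Pi$. By (3), using polynomial interpolation on the permitted cells changes $PK$ by at most $CL_0\eta$ in norm. So Proposition 10 remains valid for small $\eta$.

We claim that $\|\psi\|_\infty\le C\|\Pi(I+K)\psi\|_\infty$ on the range of $\Pi$, if $h_0$ is small. Otherwise there are partitions with diameters tending to zero and trial functions $\psi_j$ with $\|\psi_j\|_\infty=1$ and $\Pi_j(I+K)\psi_j\to0$.

Pass to a weak-\* limit $\psi$. Both $K\psi_j$ and $\Pi_jK\psi_j$ converge to $K\psi$ locally uniformly on the open faces. So $(I+K)\psi=0$, and $\psi=0$. By (11), the equation at a vertex $v$ gives
$$(2-\alpha_v)\psi_j(v)+\int_\Gamma k(v,y)\psi_j(y)\,dy\to0,$$
where $2\pi\alpha_v<4\pi$ is the interior solid angle at $v$. The integral tends to zero, so $\psi_j(v)\to0$.

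The function $(I+P_jK)\psi_j$ equals $\Pi_j(I+K)\psi_j$ on the cells and $\psi_j(v)$ on $T_v$. It therefore tends to zero uniformly. This contradicts Proposition 10 and proves the claim.

The error bound follows from $\Pi(I+K)(\varphi_h-\Pi\varphi)=\Pi K(\varphi-\Pi\varphi)$.

**Part (c).** Now let $\chi$ be the indicator of $\bigcup T_i$. Let $K_h$ have kernel $k(x_i,x_j)\lambda_j/|T_j|$ on $T_i\times T_j$, and zero elsewhere. On step functions, $I+K_h$ acts as the Nyström matrix.

Take $x\in T_i$ and $y\in T_j$ on different faces, so that $|x-y|\ge c\max(d(x),d(y))$. Moving $y$ within its face does not change the numerator of $k$. With (2), this gives
$$|K_h(x,y)-k(x,y)|\le C\eta\left(|k(x,y)|+\frac{d(x)}{(d(x)+|x-y|)^3}\right).$$
The two kernels in parentheses define bounded operators on $L^2$ and $L^\infty$, by Lemma 5 and the maximal theorem. Thus $\|K_h-\chi K\chi\|\le C\eta$.

The operator $I+\chi K\chi$ is the direct sum of a finite section and an identity. By Theorem 2 it is uniformly invertible. So is $I+K_h$, for small $\eta$, and this bounds the condition numbers. Under the refinement assumptions, dominated convergence gives $K_h\to K$ strongly in $L^2$. The sampled data converge to $g$ in $L^2$, so the solutions converge. ∎

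**Example.** Cut each face into three convex quadrilaterals, and map the $m\times m$ tensor Lobatto rule bilinearly onto each. The one-dimensional weights are $O(1/m)$, and their partial sums separate the nodes by the Chebyshev–Markov–Stieltjes inequalities. This gives sets $T_i\ni x_i$ of diameter $O(1/m)$ with $\lambda_i/|T_i|=1+O(1/m)$. Part (c) applies once the nodes with $d(x_i)<c/m$ are deleted, for a fixed large $c$. This is a three-dimensional counterpart of the method of [10].

## 6. Proof of Theorem 4

We find a plane polygon whose discrete determinant changes sign as the nodes move. We then reproduce this at the tip of a slender cone. Throughout, $P$ denotes cellwise averaging (Galerkin) or evaluation at centroids (collocation). All small parameters can be chosen to serve both methods.

### Step 1. A sign change in the plane

Let $K_\gamma$ be the operator $K$ of the cylinder $\gamma\times\mathbb R$, acting on densities independent of $t$. It maps the indicator of a segment to $1/\pi$ times the signed angle that the segment subtends. A partition of the sides of $\gamma$ gives a matrix $I+PK_\gamma$, whose entries are bounded by 1.

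Let $\gamma$ be the heptagon with successive vertices
$$(0,-1),\quad\tau(3,0),\quad\tau(0,\delta),\quad\tau(5,2\delta),\quad\tau(2,3\delta),\quad(0,1),\quad(-2,0).$$
For small $\tau,\delta>0$, the polar angle about $(-1,0)$ increases strictly along $\gamma$. So $\gamma$ is star-shaped with respect to a disc about that point.

First take one element per side. The block belonging to the three short sides is independent of $\tau$. After division by $\tau$, these sides lie one above another, over the intervals $[0,3]$, $[0,5]$ and $[2,5]$. They run leftwards, rightwards and leftwards.

As $\delta\to0$, a rightward side subtends the angle $\pi$ at points directly above it, $-\pi$ at points directly below it, and $0$ at the remaining points. For a leftward side the signs are reversed. So the block tends to
$$\begin{pmatrix}1&-1&1/3\\-3/5&1&3/5\\-1/3&1&1\end{pmatrix}\ \text{(Galerkin)},\qquad\begin{pmatrix}1&-1&0\\-1&1&1\\0&1&1\end{pmatrix}\ \text{(collocation)}.$$
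The determinants are $-4/45$ and $-1$. Fix $\delta$ so that both blocks have negative determinant.

Now let $\tau\to0$. The entries in a long side's row and a short side's column tend to zero. The block of the four long sides tends to $I+Q$, where $Q$ is the matrix $PK$ of a triangle with one side bisected. The matrix $Q$ is stochastic and irreducible, and its graph has cycles of lengths 2 and 3. So it has no eigenvalue in $(-\infty,-1]$, and $\det(I+Q)>0$. We may therefore fix $\tau$ so that the full $7\times7$ determinant is negative.

On the other hand, all sufficiently fine partitions of this $\gamma$ have positive determinant. Otherwise there would be partitions with width tending to zero, numbers $\sigma_j\in[0,1]$, and functions with
$$\|\varphi_j\|_\infty=1,\qquad\varphi_j+\sigma_jP_jK_\gamma\varphi_j=0.$$
A weak-\* limit solves $\varphi+\sigma K_\gamma\varphi=0$, so it vanishes by Proposition 8. Split $K_\gamma=W+R$ at a small fixed distance. Then $\|W\|_\infty<1$ by the wedge integral in Lemma 5, and $R\varphi_j\to0$ uniformly. This is a contradiction.

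Fix one such fine partition. On each side, slide all the interior nodes towards the initial vertex of that side. The columns of the shrinking elements tend to the corresponding unit vectors, because elements on one side do not interact. So the determinant tends to the negative $7\times7$ determinant.

We have obtained a continuous family of partitions, $0\le s\le1$, each with $N$ elements, whose matrices satisfy
$$\det M^0<0<\det M^1 .$$
Translate $\gamma$ so that its star centre is the origin.

### Step 2. A mesh on a slender cone

Let $S_\varepsilon=\{(\varepsilon z\xi,z):\xi\in\gamma,\ z\ge0\}$ and $\ell=\lceil\varepsilon^{-2}\rceil$. Triangulate $S_\varepsilon$ as follows.

* In $z\le1$, use the $N$ long triangles that join the apex to the elements of partition $s$.
* In $z\ge1+1/\ell$, use on each face the uniform lattice of triangles congruent to the part of that face in $z\le1/\ell$.
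* In the strip between, join the nodes of its two boundary lines in a pattern independent of $s$.

This mesh is conforming. Write $P=P_1+P_2$, where $P_1$ belongs to the long triangles. Put $w=\min(1,z^{-3/2})$ and $\|\varphi\|_w=\|\varphi/w\|_\infty$.

To *zoom at height $z_0$*, apply the similarity $x\mapsto(x-(0,z_0))/(\varepsilon z_0)$. The image of $S_\varepsilon$ is
$$\{((1+\varepsilon t)\xi,t):\xi\in\gamma,\ t\ge-1/\varepsilon\}.$$
In the coordinates $(\xi,t)$ it converges on bounded sets to $Z=\gamma\times\mathbb R$, together with its normals and area element.

The area element is at most $C(1+\varepsilon t)\,d\xi\,dt$, and $w/w(z_0)\le\max(1,(1+\varepsilon t)^{-3/2})$. For $x$ in a bounded set the distances to the face planes are bounded, so $|k(x,y)|\le C|t_y|^{-3}$ for large $|t_y|$. Hence, for large $L$,
$$\int_{|t_y|>L}|k(x,y)|\,\frac{w(y)}{w(z_0)}\,dy\le\frac CL,\tag{12}$$
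uniformly in $z_0$ and small $\varepsilon$. By (2) and (12), $K$ is bounded in the norm $\|\cdot\|_w$, uniformly in $\varepsilon$.

**Claim.** *For small $\varepsilon$, the operator $I+P_2K$ is invertible on $wL^\infty$, uniformly in $\varepsilon$ and $s$.*

Suppose not. By the method of continuity, there are $\varepsilon_j\to0$, parameters $s_j$, numbers $\sigma_j\in[0,1]$ and functions $\varphi_j$ with
$$\|\varphi_j\|_w=1,\qquad\|(I+\sigma_jP_2K)\varphi_j\|_w\to0.$$
Split $K=W+R$ as in Section 2, with $\varepsilon z$ in place of $r$ and a small $\kappa$ depending only on $\gamma$. The dihedral angles converge to the angles of $\gamma$. The weight varies by a factor $1+O(\varepsilon)$ on each cell and over distances $\kappa\varepsilon z$. Thus $\|P_2\|\le1+O(\varepsilon)$, and $\|P_2W\|$ stays below a constant less than 1. It follows that there are points $x_j$ with
$$|R\varphi_j(x_j)|\ge c\,w(x_j).$$

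Zoom at the height of $x_j$ and divide $\varphi_j$ by $w(x_j)$. A subsequence converges weak-\* on bounded sets to some $\varphi\in L^\infty(Z)$. The kernels of $R$ converge uniformly on bounded sets, and (12) controls their tails. So $\varphi\ne0$. In the same way, $K\varphi_j\to K\varphi$ locally uniformly on the open faces.

In any bounded part of the zoomed surface, the diameters of the lattice cells and the area of the strip are $O(\varepsilon_j)$. Hence $P_2K\varphi_j-1_{\{z>1\}}K\varphi_j\to0$ locally in $L^1$. In the limit, $\varphi+aK\varphi=0$ with $0\le a\le1$. This contradicts Proposition 8 and proves the claim.

### Step 3. A discrete null vector

Identify $c\in\mathbb R^N$ with a step function on the long triangles, and put
$$\varphi_c=(I+P_2K)^{-1}c,\qquad B^sc=c+P_1K\varphi_c .$$
Then $\varphi_c$ is piecewise constant, equals $c$ in $z<1$, and satisfies $\|\varphi_c\|_w\le C|c|$. Moreover $(I+PK)\varphi_c=B^sc$.

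Fix $z\in(0,1)$ and a point $\xi$ in an open side of $\gamma$. Zooming at height $z$ and using (12), we get
$$K\varphi_c(\varepsilon z\xi,z)\to K_\gamma c(\xi)\qquad(\varepsilon\to0),$$
and these values are uniformly bounded. On a long triangle, area is proportional to $z\,dz\,d\xi$. Its centroid has $z=\frac23$, with $\xi$ the midpoint of the element. For either method, therefore, $B^s\to M^s$.

Fix $\varepsilon$ so small that the claim holds and $\det B^0<0<\det B^1$.

The matrix $B^s$ is continuous in $s$. To see this, regard $PK$ as an infinite matrix acting on cell values with the norm $\|\cdot\|_w$. Its entries are continuous in $s$, and only finitely many cells move. The rows of these cells have uniformly small weighted tails. Their columns are $O(z^{-2})=o(w)$ at infinity. So the matrices of $P_1K$ and $P_2K$ are continuous in norm, and hence so is $B^s$.

Thus $\det B^s=0$ for some $s$. For this mesh there is a piecewise constant $\varphi\ne0$ with
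$$(I+PK)\varphi=0,\qquad|\varphi|\le\min(1,z^{-3/2}).\tag{13}$$

### Step 4. The pyramid

Let $\Omega$ be the pyramid bounded by $S_\varepsilon$ and the plane $z=1$. It is star-shaped with respect to a ball, hence Lipschitz.

For $n>\ell+1$, scale the mesh of Step 3 by $\ell/n$ and restrict it to $z\le1$. Cut the base into seven triangles from its star centre, and subdivide each uniformly into $n^2$ triangles. The resulting triangulation of $\partial\Omega$ is conforming. Each triangle is congruent to $1/n$ times one of finitely many fixed triangles, so the family is shape-regular and quasi-uniform. It differs from uniform subdivision only in a fixed number of triangles at the apex.

The discrete equations are invariant under scaling. Dilate the pyramid to height $J=n/\ell$. Let $\varphi_n$ equal $\varphi$ on the lateral faces and zero on the base. Its $L^2$ and $L^\infty$ norms are bounded below as $n\to\infty$.

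On the lateral faces the residual $(I+PK)\varphi_n$ equals $-PK_{S_\varepsilon}(\varphi1_{\{z>J\}})$. By (2) and (13) it is $O(J^{-3/2})$. On the base it is at most
$$CJ^{-2}\int_{z<J/2}|\varphi|+C\sup_{z\ge J/2}|\varphi|\le CJ^{-3/2}.$$
The total area is $O(J^2)$. Therefore
$$\frac{\|(I+PK)\varphi_n\|_\infty}{\|\varphi_n\|_\infty}\le Cn^{-3/2},\qquad\frac{\|(I+PK)\varphi_n\|_2}{\|\varphi_n\|_2}\le Cn^{-1/2}.$$

Suppose the matrices are nonsingular for all large $n$. Then the maps from $g$ to the discrete solution have unbounded norms. For collocation we use here that values at the centroids can be interpolated by a continuous function with the same supremum norm. The uniform boundedness principle supplies the required $g$. ∎

## 7. Scope

The constants in Theorems 1–3 come from compactness arguments and are not explicit. The meshes in Theorem 4 have a fixed but large shape-regularity constant. We do not decide whether the unmodified methods can also fail on exactly uniform subdivisions of a fixed triangulation.
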